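\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}

\newtheorem{numthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\def\C{\mathbb C}
\def\P{\mathbb P}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cO{\mathcal O}
\def\qi{\mathbf i}
\def\qj{\mathbf j}
\def\om{\omega}
\def\la{\lambda}
\def\lra{\longrightarrow}
\def\nd{\textnormal{d}}
\def\ne{\textnormal{e}}
\def\id{\textnormal{id}}
\def\pt{\textnormal{pt}}
\def\vol{\textnormal{vol}}
\def\GW{\textnormal{GW}}
\def\PD{\textnormal{PD}}
\def\SU{\textnormal{SU}}

\begin{document}

\title{Rationally Connected Symplectic Manifolds of Unbounded Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
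The volume of a polarized projective manifold is bounded in terms of the degree
of an irreducible curve through two general points.
We show that the symplectic analogue of this bound fails in every even dimension
$2n\ge6$, even for integral forms that deform to toric K\"ahler forms.
The examples come from a surgery, built from symplectic cuts and two local
$\SU(2)$-actions, which adds arbitrarily large volume inside a fixed product
neighborhood of a two-sphere.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{intro_sec}

\noindent
Rational curves control much of the geometry of the projective manifolds they connect.
Suppose $L$ is an ample line bundle over a projective $n$-fold~$X$ and
a general point of~$X$ can be joined to a fixed point by an irreducible curve
of $L$-degree at most~$d$.
A nonzero section of~$L^m$ then vanishes at the fixed point to order at most~$md$,
and a count of sections gives
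\begin{equation}\label{alg_e}
L^n\le d^n\,;
\end{equation}
see \cite[Section~V.2]{Ko}.
This inequality turns estimates on rational curves into estimates on the degree in
the proofs of the boundedness of Fano manifolds by Campana~\cite{Ca}, Nadel~\cite{Na},
and Koll\'ar-Miyaoka-Mori~\cite{KMM}.\\

\noindent
Both sides of~\eqref{alg_e} make sense in symplectic topology.
The following notion, central to the symplectic birational geometry program
of Li and Ruan~\cite{LR}, is compared with its algebraic counterpart in \cite{Vo,Ti}.

\begin{dfn}\label{RC_dfn}
A closed connected symplectic manifold $(X,\om)$ is
\textsf{rationally connected in a class} $A\in H_2(X;\Z)$ if some genus~0
Gromov-Witten invariant of the form $\GW_A(\pt,\pt,\beta_3,\ldots,\beta_\ell)$
is nonzero.
\end{dfn}

\noindent
If $X$ has dimension~$2n$, the analogue of~\eqref{alg_e} for such a class is
\begin{equation}\label{symp_e}
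\int_X\om^n\le\om(A)^n\,.
\end{equation}
It holds for $n=2$; see Proposition~\ref{dim4_prp}.
For $n\ge3$, the counting argument is unavailable, since a generic almost complex
structure has no holomorphic sections to count.
Boundedness results in these dimensions, such as those of~\cite{KSZ},
rely instead on large symmetry groups.
We know of no earlier proof of or counterexample to~\eqref{symp_e} for $n\ge3$.\\

\noindent
We show that, for every $n\ge3$, the left-hand side of~\eqref{symp_e} is not bounded
by {\it any} function of~$\om(A)$.
Our examples have integral symplectic classes, have the Betti numbers of~$(\P^1)^n$,
and are deformation equivalent to projective toric manifolds.
They satisfy $\om(A)=n+2$, while their volumes tend to infinity.
It follows that the Hofer-Zehnder capacity of a closed symplectic manifold
does not bound its volume either.
The examples are not monotone, and we make no claim about~\eqref{symp_e}
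for monotone manifolds.\\

\noindent
The construction rests on the correspondence between Hamiltonian loops and
symplectic fibrations over~$S^2$ developed in \cite{LM,Po96}.
If a loop is generated by a Hamiltonian~$H$,
the smallest available area of the base is governed by $-\min H$,
while the volume is governed by the integral of~$H$.
We apply this to the iterates of a circle action on the one-point blowup of~$\P^2$.
Lower bounds for the Hofer lengths of these iterates are obtained in \cite{Po97,Mc02};
compactly supported loops with nonzero Calabi invariant are constructed in~\cite{Ki}.
The estimate we need goes in the opposite direction to these lower bounds.
We show that the iterates can be generated by Hamiltonians that are
{\it uniformly} bounded below, though their integrals tend to infinity.
For this we use two overlapping open subsets, each with its own $\SU(2)$-action
extending the given circle action.
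On each of them we shorten the flow by writing it as a commutator,
a device that goes back to~\cite{EP}.
The part of the Hamiltonian left over is nonnegative.\\

\noindent
Section~\ref{not_sec} fixes our conventions.
Theorems~\ref{local_thm} and~\ref{main_thm} are stated in Section~\ref{main_sec}
and established in Sections~\ref{local_sec} and~\ref{mainpf_sec}, respectively.
Section~\ref{dim4_sec} treats the four-dimensional case.

\section{Notation and conventions}
\label{not_sec}

\subsection{Hamiltonian flows}

\noindent
For a symplectic $2n$-manifold $(X,\om)$, let $\vol(X)=\int_X\om^n/n!$.
The vector field~$\zeta_H$ of a function~$H$ is defined by
$\om(\zeta_H,\cdot)=-\nd H$.
If time-dependent Hamiltonians $H_t$ and~$G_t$ generate isotopies $\phi_t$ and~$\psi_t$,
then
\begin{equation}\label{comp_e}
H_t+G_t\circ\phi_t^{-1}\qquad\hbox{generates}\qquad \phi_t\circ\psi_t\,.
\end{equation}
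We write $S^1=\R/\Z$.
A \textsf{loop Hamiltonian} on a closed symplectic manifold~$F$ is a smooth function
$H\!:F\times S^1\lra\R$ whose isotopy $(\la_t)$ satisfies $\la_1=\id$.
We do {\it not} normalize Hamiltonians to have mean zero.
For $b>0$, let
$$D(b)=\big\{z\in\C\!:\pi|z|^2<b\big\}$$
be the open disk of area~$b$.
The function $\pi|z|^2$ generates the rotation of period~1.\\

\noindent
Let $S$ be the round two-sphere of area~1.
We identify $\SU(2)$ with the unit quaternions and its Lie algebra with
the imaginary quaternions.
This group acts on~$S$ by rotations.
Denote by $\mu_\xi\!:S\lra\R$ the Hamiltonian of mean zero generating
the action of~$\ne^{t\xi}$.
It is linear in~$\xi$.
If $|\xi|=\pi$, this action is a rotation of period~1 and
$\mu_\xi$ pushes the area measure forward to the Lebesgue measure on $[-1/2,1/2]$.
Thus,
\begin{equation}\label{mu_e}
|\mu_\xi|\le\frac{|\xi|}{2\pi}\,,\qquad \int_S\mu_\xi=0,\qquad
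\mu_\xi(gv)=\mu_{g^{-1}\xi g}(v)\quad\forall~g\in\SU(2),~v\in S.
\end{equation}

\subsection{Gromov-Witten invariants}

\noindent
We use two standard properties of the genus~0 invariants
$\GW_A(\beta_1,\beta_2,\beta_3)$; see \cite{MS,LT}.
They do not change under deformations of the symplectic form.
Furthermore, suppose $J$ is a tame almost complex structure and
the classes~$\beta_i$ are represented by submanifolds.
If the space of three-pointed stable $J$-holomorphic maps in the class~$A$
meeting these submanifolds consists of a single embedded sphere,
and this sphere is cut out transversely, then the invariant is its sign.

\section{Main results}
\label{main_sec}

\noindent
Our first theorem provides the surgery.

\begin{numthm}\label{local_thm}
Suppose $a,b>1$ and $k\in\Z^{\ge0}$.
There exists a symplectic six-manifold~$W_k$ such~that
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item the complement of a compact subset of~$W_k$ is symplectomorphic to
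the complement of a compact subset of $D(b)\times S\times D(a)$,
by a map identifying the ends;
\item $W_k$ is diffeomorphic to $S^2\times\R^4$;
\item $\vol(W_k)=ab+k/6$.
\end{enumerate}
\end{numthm}

\noindent
Any symplectic six-manifold containing $D(b)\times S\times D(a)$ with $a,b>1$
can thus be modified inside this subset so that its volume grows by~$k/6$.
This is the total volume of $k$~balls of capacity~1.
Applying this surgery to the product of~$\P^1$ with a one-point blowup of~$\P^2$,
we obtain the following manifolds.\\

\noindent
For $n\ge3$ and $k\in\Z^{\ge0}$, let
$$B=(\P^1)^{n-1},\qquad V=\cO\oplus\cO(1,2k,0,\ldots,0)\lra B,\qquad
\varpi\!:X_{n,k}\equiv\P V\lra B.$$
Denote by $\Sigma\subset X_{n,k}$ the toric section with normal bundle
$\cO(-1,-2k,0,\ldots,0)$, by $C\subset B$ the small diagonal,
by $C_\Sigma\subset\Sigma$ its lift, and by~$f$ the class of a fiber of~$\varpi$.
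Define
\begin{equation}\label{A_e}
A=[C_\Sigma]+(k+1)f\in H_2(X_{n,k};\Z).
\end{equation}

\begin{numthm}\label{main_thm}
For all $n\ge3$ and $k\in\Z^{\ge0}$, the manifold $X_{n,k}$ carries
a symplectic form~$\om$ such~that
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item\label{def_it} $[\om]$ is integral and $\om$ is deformation equivalent
to a toric K\"ahler form;
\item\label{vol_it} $\om(A)=n+2$ and $\vol(X_{n,k},\om)=5+k/6$;
\item\label{GW_it} $\GW_A(\pt,\pt,f)=1$.
\end{enumerate}
\end{numthm}

\noindent
For $n=3$, the two sides of~\eqref{symp_e} are $30+k$ and~$125$,
and so this inequality fails for all $k\ge96$.
The failure is not caused by reducible curves, which~\eqref{alg_e} does not allow.
Symplectic six-manifolds are semipositive.
For a generic $\om$-compatible~$J$ and generic constraints,
the invariant in~\ref{GW_it} therefore counts simple $J$-holomorphic spheres
\cite[Section~7.1]{MS}.
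Two generic points of~$X_{3,k}$ thus lie on an irreducible curve of area~5.

\begin{crl}\label{HZ_crl}
For every $n\ge3$, there are closed simply connected integral symplectic $2n$-manifolds
of arbitrarily large volume whose Hofer-Zehnder capacity is at most $n+2$.
\end{crl}

\begin{proof}
If $\GW_A(\pt,\pt,\beta)\neq0$ for a class~$\beta$ of even degree,
then the Hofer-Zehnder capacity is at most~$\om(A)$; see \cite{Lu,Us}.
The claim thus follows from Theorem~\ref{main_thm}.
\end{proof}

\section{Proof of Theorem~\ref{local_thm}}
\label{local_sec}

\noindent
Section~\ref{cut_subs} recalls how a loop Hamiltonian determines a symplectic manifold.
The loop we need is constructed in Section~\ref{loop_subs}
from the fiberwise rotations of Section~\ref{rot_subs}.

\subsection{Symplectic cuts along loops}
\label{cut_subs}

\noindent
Let $(F,\om_F)$ be a closed connected symplectic manifold,
$H$ be a loop Hamiltonian on~$F$ with isotopy~$(\la_t)$, and $a>-\min H$.
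We endow $F\times S^1\times\R$ with the form $\om_F+\nd s\wedge\nd t$.
The pullback of~$\om_F$ by $(p,t)\mapsto\la_t(p)$ is
$\om_F+\nd(H_t\circ\la_t)\wedge\nd t$.
Therefore,
$$\Psi(p,t,s)=\big(\la_t(p),t,s-H_t(\la_t(p))\big)$$
is a symplectomorphism of $F\times S^1\times\R$.
It pulls $s+H$ back to~$s$.
Each of the functions $s$ and $s+H$ thus generates a free circle action.\\

\noindent
We cut at the disjoint levels $s+H=0$ and $s=a$ as in~\cite{Le}.
This collapses the orbits in the two boundary components of
$$\big\{(p,t,s)\!:-H_t(p)\le s\le a\big\}$$
and produces a closed symplectic manifold $E(H,a)$ with
\begin{equation}\label{volE_e}
\vol\big(E(H,a)\big)=a\,\vol(F)+\int_0^1\!\!\int_F H_t\,\nd\vol\,\nd t.
\end{equation}
The level $s=a$ collapses to a copy $F_\infty$ of $(F,\om_F)$ with trivial normal bundle.
Via~$\Psi$ and $w=\sqrt{s/\pi}\,\ne^{2\pi it}$,
the complement of~$F_\infty$ is identified with
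\begin{equation}\label{star_e}
\big\{(p,w)\in F\times\C\!:\ s<a+H_t(\la_t(p))\big\}.
\end{equation}
The fibers of this set over~$F$ are star-shaped neighborhoods of $0\in\C$.

\begin{lmm}\label{cut_lmm}
Suppose $(H^\sigma,a_\sigma)_{\sigma\in[0,1]}$ is a smooth family of pairs as above.
The manifolds $E(H^\sigma,a_\sigma)$ can be identified, by diffeomorphisms that are
the identity on~$F_\infty$, so that their symplectic forms~$\om_\sigma$
form a smooth path.
The cohomology class
\begin{equation}\label{class_e}
[\om_\sigma]-\frac{\vol(E(H^\sigma,a_\sigma))}{\vol(F)}\,\PD[F_\infty]
\end{equation}
is independent of~$\sigma$.
\end{lmm}

\begin{proof}
The cuts are the fibers of a proper submersion over $[0,1]$
containing $[0,1]\times F_\infty$.
The first claim thus follows from Ehresmann's theorem.\\

\noindent
By~\eqref{star_e}, the inclusion of a parallel copy of~$F_\infty$ into the complement
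of~$F_\infty$ is a homotopy equivalence.
A real degree~2 class that vanishes on~$F_\infty$ therefore vanishes on its complement,
and so is a multiple of $\PD[F_\infty]$.
In particular, $[\om_\sigma]=[\om_0]+\tau\,\PD[F_\infty]$ for some $\tau\in\R$.
Since $\PD[F_\infty]^2=0$, the volumes of $\om_\sigma$ and~$\om_0$ differ
by $\tau\,\vol(F)$.
This gives the second claim.
\end{proof}

\subsection{Fiberwise rotations}
\label{rot_subs}

\noindent
We call a smooth map $g\!:\R\times[0,1]\lra\SU(2)$ \textsf{admissible} if
\begin{equation}\label{adm_e}
g(r,0)=1,\qquad g(0,t)=1,\qquad g(r,1)=\ne^{\pi\qi r}
\qquad\forall~r\in\R,~t\in[0,1].
\end{equation}
For such a map, let $\xi=(\partial_tg)g^{-1}$ and $\eta=g^{-1}\partial_rg$.
If $u\!:D(b)\lra\R$ is a smooth compactly supported function, define
\begin{equation}\label{G_e}
G^{g,u}_t\!:D(b)\times S\lra\R,\qquad G_t^{g,u}(z,v)=\mu_{\xi(u(z),t)}(v).
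\end{equation}
This function is compactly supported because $\xi(0,t)=0$.
Its integral vanishes by~\eqref{mu_e}.

\begin{lmm}\label{rot_lmm}
The time~1 map of $G^{g,u}$ does not depend on the admissible map~$g$.
It equals the time~1 map of the autonomous Hamiltonian $u\,\mu_{\pi\qi}$.
\end{lmm}

\begin{proof}
Let $\psi^\tau$ be the Hamiltonian flow of~$u$ on~$D(b)$.
We claim that the isotopy of~$G^{g,u}$~is
\begin{equation}\label{flow_e}
(z,v)\longmapsto\big(\psi^{\tau(t)}(z),\,g(r,t)v\big),
\qquad\hbox{where}\quad r=u(z),~~\tau(t)=\mu_{\eta(r,t)}(v).
\end{equation}
This map is the identity at $t=0$ and preserves~$u$.
The $S$-component of the vector field of~$G_t^{g,u}$ is the infinitesimal rotation
by~$\xi(r,t)$, which agrees with the $t$-derivative of $g(r,t)v$.
Its $D(b)$-component at the image point in~\eqref{flow_e} is
$\mu_{\partial_r\xi}(gv)\,\zeta_u$.
Since $\partial_t\eta=g^{-1}(\partial_r\xi)g$, \eqref{mu_e} gives
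$$\tau'(t)=\mu_{g^{-1}(\partial_r\xi)g}(v)=\mu_{\partial_r\xi}(gv).$$
This establishes~\eqref{flow_e}.\\

\noindent
At $t=1$, the map~\eqref{flow_e} involves only $g(\cdot,1)$,
which is prescribed by~\eqref{adm_e}.
The admissible map $g_0(r,t)=\ne^{\pi\qi rt}$ has $G^{g_0,u}_t=u\,\mu_{\pi\qi}$.
\end{proof}

\begin{lmm}\label{short_lmm}
There is a smooth family $(g_\sigma)_{\sigma\in[0,1]}$ of admissible maps,
starting at $g_0(r,t)=\ne^{\pi\qi rt}$, such that for every~$u$
\begin{equation}\label{short_e}
\big|G_t^{g_1,u}\big|\le\frac12\qquad\hbox{and}\qquad
G_t^{g_1,u}(z,v)=0\quad\hbox{if}~u(z)\in2\Z.
\end{equation}
\end{lmm}

\begin{proof}
Define
$$g_1(r,t)=\ne^{\pi\qi r/2}\,\ne^{\pi\qj t/2}\,\ne^{-\pi\qi r/2}\,\ne^{-\pi\qj t/2}\,.$$
Conjugation by $\ne^{\pi\qj/2}=\qj$ takes $\qi$ to~$-\qi$, and so
$g_1(r,1)=\ne^{\pi\qi r}$.
If $r\in2\Z$, then $\ne^{\pi\qi r/2}=\pm1$ and $g_1(r,t)=1$ for all~$t$.
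Thus, $g_1$ is admissible and satisfies the second property in~\eqref{short_e}.
Each of its two $t$-dependent factors has speed~$\pi/2$.
Therefore, $|\xi|\le\pi$ and the first property follows from~\eqref{mu_e}.\\

\noindent
The pointwise product $h=g_0^{-1}g_1$ equals~1 if $r=0$ or $t\in\{0,1\}$.
The maps $g_\sigma(r,t)=g_0(r,t)h(\sigma r,t)$ are thus admissible
and join $g_0$ to~$g_1$.
\end{proof}

\subsection{The loop}
\label{loop_subs}

\noindent
Fix $a,b>1$.
On $\C\times S$, let $x=\pi|z|^2$ and $y=\mu_{\pi\qi}$.
The circle action generated by $x+y$ is free on the level $b+1/2$.
From now on, $F$ denotes the symplectic cut of $\{x+y\le b+1/2\}$ at this level.
It is a one-point blowup of~$\P^2$, with toric moment map $(x,y)$ and moment polygon
$$\Delta=\big\{(x,y)\!:\ x\ge0,~|y|\le1/2,~x+y\le b+1/2\big\}.$$

\noindent
Let $x'=b+1/2-x-y$.
The integral affine involution $(x,y)\mapsto(x',y)$ preserves~$\Delta$.
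By Delzant's theorem~\cite{De}, it lifts to a symplectomorphism of~$F$.
Each of the open subsets
$$U_1=\{x<b\}\qquad\hbox{and}\qquad U_2=\{x'<b\}=\{x+y>1/2\}$$
of~$F$ is thus identified with $D(b)\times S$.
Under both identifications, $y=\mu_{\pi\qi}$.
The function $\pi|z|^2$ corresponds to $x$ on~$U_1$ and to $x'$ on~$U_2$.

\begin{prp}\label{loop_prp}
For every $k\in\Z^{\ge0}$, there is a loop Hamiltonian~$H$ on~$F$ such~that
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item\label{supp_it} all functions $H_t$ are supported in one compact subset $K\subset U_1$;
\item\label{bnd_it} $H>-a$ and $\int_0^1\!\int_FH_t\,\nd\vol\,\nd t=k/6$;
\item\label{hom_it} $H$ is joined to $-2ky$ by a smooth path of loop Hamiltonians.
\end{enumerate}
\end{prp}

\begin{proof}
Since $b>1$, we can choose $1/2<c<c'<b-1/2$ and a smooth nondecreasing function
$\chi\!:\R\lra[0,1]$ equal to~0 on $(-\infty,c]$ and to~1 on $[c',\infty)$.
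Define
$$P=2ky\big(\chi(x+y)-\chi(x)\big),\qquad
u_1=-2k\big(1-\chi(x)\big),\qquad u_2=-2k\,\chi(x+y).$$
These functions satisfy
\begin{equation}\label{split_e}
P+u_1y+u_2y=-2ky\qquad\hbox{and}\qquad P\ge0;
\end{equation}
the inequality holds because $\chi$ is nondecreasing.
The function~$P$ vanishes unless $c-1/2\le x\le c'+1/2$,
and this interval is contained in~$(0,b)$.
Thus,
\begin{equation}\label{intP_e}
\int_FP\,\nd\vol
=2k\int_{-1/2}^{1/2}\!\!y\int_\R\big(\chi(x+y)-\chi(x)\big)\nd x\,\nd y
=2k\int_{-1/2}^{1/2}\!\!y^2\,\nd y=\frac k6\,.
\end{equation}

\noindent
The function $u_i$ is supported in~$U_i$, where it is the pullback of
a compactly supported function on~$D(b)$.
For an admissible map~$g$, the Hamiltonian $G^{g,u_i}$ on~$U_i$ therefore
extends by zero to~$F$.
Let $\alpha^{g,i}_t$ be its isotopy and $\phi_t$ be the flow of~$P$.
By~\eqref{comp_e}, the isotopy
$\la^g_t=\phi_t\circ\alpha_t^{g,1}\circ\alpha_t^{g,2}$ is generated~by
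\begin{equation}\label{Hg_e}
H^g_t=P+G_t^{g,u_1}\circ\phi_t^{-1}
+G_t^{g,u_2}\circ\big(\phi_t\circ\alpha_t^{g,1}\big)^{-1}.
\end{equation}
The functions $P$, $u_1y$, and $u_2y$ Poisson commute, since they are functions
of $(x,y)$.
By~\eqref{split_e}, this implies that $H^{g_0}_t=-2ky$ and $\la_1^{g_0}=\id$.
By Lemma~\ref{rot_lmm}, $\la_1^g=\id$ for every admissible~$g$.\\

\noindent
Let $g=g_1$ be as in Lemma~\ref{short_lmm}.
By \eqref{short_e}, \eqref{split_e}, \eqref{intP_e},
and the vanishing of the integral of~\eqref{G_e},
\begin{equation}\label{Hg1_e}
H_t^{g_1}\ge-1\qquad\hbox{and}\qquad \int_FH_t^{g_1}\,\nd\vol=\frac k6\,.
\end{equation}
The function $u_1$ takes values in~$2\Z$ outside of $\{c\le x\le c'\}$,
and $u_2$ does so outside of $\{c\le x+y\le c'\}$.
By~\eqref{short_e}, the Hamiltonians $P$, $G^{g_1,u_1}$, and $G^{g_1,u_2}$
are thus supported~in
$$K=\big\{x\le c'+1/2\big\}\subset U_1.$$
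Their isotopies fix every point of $F-K$, and so $H^{g_1}$ is supported in~$K$ as well.\\

\noindent
It remains to make the Hamiltonians periodic in~$t$.
Since $a>1$, there is a smooth function $\vartheta\!:[0,1]\lra[0,1]$,
equal to~0 near~0 and to~1 near~1, with $0\le\vartheta'<a$.
For every admissible~$g$, the function $\vartheta'(t)H^g_{\vartheta(t)}$
is a loop Hamiltonian.
We take~$H$ to be this function for $g=g_1$.
It satisfies~\ref{supp_it}, and it satisfies~\ref{bnd_it} by~\eqref{Hg1_e}.
The family $(g_\sigma)$ joins~$H$ to $-2k\vartheta'(t)y$.
The latter is joined to $-2ky$ by linear interpolation,
which consists of loop Hamiltonians because $\int_0^1\vartheta'=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local_thm}]
Let $H$ and $K$ be as in Proposition~\ref{loop_prp}.
The isotopy of~$H$ preserves~$U_1$.
We can thus define $W_k\subset E(H,a)$ to be the open subset
where $p\in U_1$ and $s<a$.
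The same construction with $H=0$ yields $U_1\times D(a)=D(b)\times S\times D(a)$.\\

\noindent
Choose $a'\in(0,a)$ with $H>-a'$.
In both manifolds, the points with $p\in K$ and $s\le a'$ form a compact subset.
The identity map in the coordinates $(p,t,s)$ induces a symplectomorphism
between the complements of these subsets, which identifies the ends.
By~\eqref{star_e}, $W_k$ is diffeomorphic to $U_1\times\C$.
By Proposition~\ref{loop_prp}\ref{bnd_it}, its volume is
$a\,\vol(U_1)+k/6=ab+k/6$.
\end{proof}

\section{Proof of Theorem~\ref{main_thm}}
\label{mainpf_sec}

\noindent
We establish \ref{def_it} and~\ref{vol_it} in Section~\ref{form_subs}.
By~\ref{def_it}, the invariant in~\ref{GW_it} can be computed using any K\"ahler form;
this is done in Section~\ref{GW_subs}.

\subsection{The symplectic form}
\label{form_subs}

\noindent
Suppose first that $n=3$.
We apply Proposition~\ref{loop_prp} with $a=b=2$, so that $\vol(F)=5/2$.
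Let $\om$ be the symplectic form on $E(H,2)$.
By~\eqref{volE_e}, its volume is $5+k/6$.\\

\noindent
Choose an integer $N>k$ so large that $N>-\min H^\sigma$ for every~$H^\sigma$
on the path of Proposition~\ref{loop_prp}\ref{hom_it}.
We first move the parameter~$a$ from 2 to~$N$ and then follow this path.
By Lemma~\ref{cut_lmm}, $E(H,2)$ is deformation equivalent to $E(-2ky,N)$.
The latter is the toric manifold with the moment polytope
\begin{equation}\label{poly_e}
\big\{(x,y,s)\!:\ x\ge0,~x+y\le5/2,~|y|\le1/2,~2ky\le s\le N\big\}.
\end{equation}
Let $\kappa$ be its K\"ahler form.\\

\noindent
Denote by $\nu=(0,-1,0)$ the inward normal of the facet $y=1/2$.
The other inward normals are $-\nu$ and two pairs satisfying
$$(1,0,0)+(-1,-1,0)=\nu\qquad\hbox{and}\qquad (0,0,-1)+(0,-2k,1)=2k\nu.$$
This is the fan of~$X_{3,k}$.
The facet $y=1/2$ corresponds to~$\Sigma$, and the facet $s=N$ corresponds to
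$F_\infty=\varpi^{-1}(\P^1\times\pt)$.
The edges of~\eqref{poly_e} have lattice lengths 1, 2, 3, and $N\pm k$,
and so $[\kappa]$ is integral.
The fibers of~$\varpi$ have area~1, while the two rulings of~$\Sigma$
have areas 2 and $N-k$.
By~\eqref{A_e},
$$\kappa(A)=2+(N-k)+(k+1)=N+3\qquad\hbox{and}\qquad A\cdot F_\infty=1.$$

\noindent
The volume of~\eqref{poly_e} is
$$\int_{-1/2}^{1/2}\Big(\frac52-y\Big)(N-2ky)\,\nd y=\frac{5N}2+\frac k6\,.$$
Since the class~\eqref{class_e} is constant along the deformation, it follows that
$$[\om]=[\kappa]-(N-2)\,\PD[F_\infty].$$
Thus, $[\om]$ is integral and $\om(A)=5$.\\

\noindent
For $n>3$, we have $X_{n,k}=X_{3,k}\times(\P^1)^{n-3}$.
We take the product of the above form with forms of area~1 on the remaining factors.
This does not change the volume and adds $n-3$ to~$\om(A)$.
We have thus established \ref{def_it} and~\ref{vol_it}.

\subsection{The Gromov-Witten invariant}
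\label{GW_subs}

\noindent
The restriction $V|_C$ has degree $2k+1$ and is therefore smoothly isomorphic to
$\cO(k)\oplus\cO(k+1)$.
Choose a unitary connection on~$V$ whose restriction to~$C$
induces the latter holomorphic structure.
It determines a horizontal distribution on $X=X_{n,k}$.
Let $J$ be the almost complex structure on~$X$ that is standard on the fibers
and is lifted from~$B$ on this distribution.
The map~$\varpi$ is then $J$-holomorphic, and
$$Y\equiv\varpi^{-1}(C)\approx\P\big(\cO(k)\oplus\cO(k+1)\big)$$
is biholomorphic to the blowup of~$\P^2$ at a point.\\

\noindent
Let $\kappa$ and $\kappa_B$ be K\"ahler forms on $X$ and~$B$.
The quadratic form $w\mapsto\varpi^*\kappa_B(w,Jw)$ is nonnegative and
vanishes only on vertical vectors, and $\kappa(w,Jw)>0$ for all nonzero vertical~$w$.
By compactness, the K\"ahler form $\kappa+R\,\varpi^*\kappa_B$ tames~$J$ for large~$R$.
We can thus use~$J$ to compute the invariant.\\

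\noindent
The homomorphism $H_2(Y;\Z)\lra H_2(X;\Z)$ is injective.
The section $C_\Sigma$ has self-intersection $-(2k+1)$ in~$Y$.
By~\eqref{A_e}, $A$ is thus the section class in~$Y$ of self-intersection~1,
i.e.~the pullback of the class of a line in~$\P^2$.
Fix distinct points $q_1,q_2,q_3\in C$ and points $p_1,p_2\in Y$ over $q_1,q_2$
that are not on the exceptional curve.
Since $p_1$ and $p_2$ lie in different fibers, the line through their images in~$\P^2$
misses the blown up point.
It lifts to a holomorphic section $\ell\subset Y$.

\begin{lmm}\label{uniq_lmm}
Up to isomorphism, there is exactly one genus~0 stable $J$-holomorphic map
$(u;z_1,z_2,z_3)$ in the class~$A$ such~that
$$u(z_1)=p_1,\qquad u(z_2)=p_2,\qquad \varpi(u(z_3))=q_3.$$
It is an isomorphism from $\P^1$ onto~$\ell$.
\end{lmm}

\begin{proof}
Each of the $n-1$ components of $\varpi\circ u$ is a holomorphic map to~$\P^1$
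of degree~1.
It is thus an isomorphism on one irreducible component of the domain and
is constant on all others.
It takes distinct values at $z_1,z_2,z_3$.
These three points therefore retract to distinct points of the distinguished
irreducible component.
A tree of spheres has only one irreducible component with this property,
and so the distinguished component is the same for all $n-1$ maps.
The maps agree at three of its points and hence coincide.
We conclude that the image of~$u$ lies in~$Y$.\\

\noindent
The only effective divisor in~$Y$ in the class~$A$ containing $p_1$ and $p_2$ is~$\ell$.
Thus, $u$ takes one irreducible component isomorphically onto~$\ell$
and is constant on the rest.
By stability, a tree of constant components would carry at least two marked points.
This is impossible, since $q_1,q_2,q_3$ are distinct.
The marked points are determined because $\ell$ is a section over~$C$.
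\end{proof}

\begin{lmm}\label{reg_lmm}
The map $u$ of Lemma~\ref{uniq_lmm} is cut out transversely and has sign~$+1$.
\end{lmm}

\begin{proof}
We fix the three marked points in the domain.
Let $D_u$ be the linearized Cauchy-Riemann operator on the space of sections
of $u^*TX$ that vanish at $z_1,z_2$ and are vertical at~$z_3$.
There is an exact sequence
$$0\lra u^*\ker\nd\varpi\approx\cO(1)\lra u^*TX\lra
(\varpi\circ u)^*TB\approx\cO(2)^{\oplus(n-1)}\lra0.$$
Since $\varpi$ is $J$-holomorphic, $D_u$ preserves the subbundle and induces
the standard $\bar\partial$-operator on the quotient.
Its restriction to the subbundle is also standard, because vertical deformations of~$u$
stay in the complex surface~$Y$.
With the constraints imposed, these two operators are the $\bar\partial$-operators
of $\cO(-1)^{\oplus(n-1)}$ and~$\cO(-1)$, respectively.
Both are isomorphisms, and therefore so is~$D_u$.\\

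\noindent
With respect to a complex splitting of the sequence, $D_u$ is triangular.
Scaling its off-diagonal term to zero deforms it through isomorphisms
to a complex linear operator.
Its sign is thus~$+1$.
\end{proof}

\noindent
By Lemmas~\ref{uniq_lmm} and~\ref{reg_lmm}, $\GW_A(\pt,\pt,f)=1$.
This completes the proof of Theorem~\ref{main_thm}.

\section{The four-dimensional case}
\label{dim4_sec}

\noindent
The following consequence of McDuff's work shows that the restriction $n\ge3$
in Theorem~\ref{main_thm} is necessary.

\begin{prp}\label{dim4_prp}
If a closed connected symplectic four-manifold $(X,\om)$ is rationally connected
in a class~$A$, then $\int_X\om^2\le\om(A)^2$.
\end{prp}

\begin{proof}
For a generic compatible~$J$, a generic pair of points of~$X$ lies on a simple
$J$-holomorphic sphere in the class~$A$.
The space of such spheres with two marked points has dimension $2c_1(A)+2$,
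and so $c_1(A)\ge3$.
By the adjunction inequality, $A\cdot A\ge c_1(A)-2\ge1$.
A closed symplectic four-manifold containing a simple $J$-holomorphic sphere
with $c_1\ge2$ is a blowup of a rational or ruled surface;
see~\cite{Mc92} and \cite[Chapter~7]{We}.
In particular, $b^+(X)=1$.
The reverse Cauchy-Schwarz inequality for the intersection form then gives
$$\om(A)^2\ge(A\cdot A)\int_X\om^2\ge\int_X\om^2\,.$$
This establishes the claim.
\end{proof}

\end{document}
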